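\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\begin{document}
\title{{\normalsize $C_k$-MOVES ON SPINES OF SEIFERT SURFACES\\
AND THE ORIENTATION OF KNOTS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace*{-15mm}
{\small
\begin{quote}
\begin{center}A{\sc bstract}\end{center}
\hspace*{1em} It is an old problem whether the Kontsevich integral can tell
a knot from its reverse. Its terms with at most four loops are known to be
unable to do so. We solve the problem for the rational form of the Kontsevich
integral, due to Garoufalidis and Kricker: its $l$-loop term detects the
orientation of knots for every $l\geq 3$. The examples bound disk/band surfaces
whose spines have been changed by $C_{2l-1}$-moves, and they are separated
from their reverses by an iterated residue at roots of the Alexander polynomial.
It follows that the $3$-loop term separates some unoriented knots with the same
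quantum invariants, and that the hair map has infinite dimensional kernel
already at three loops. The problem for Vassiliev invariants themselves remains open.
\end{quote}}

\bigskip\noindent
{\bf 1. The rational Kontsevich integral and the orientation of knots}

\medskip
A {\it trivalent graph} will always be finite and connected, with a cyclic
order of the three half-edges at each vertex. Multiple edges, and edges with
both ends at one vertex, are allowed. The {\it rank} of a graph is its first
Betti number, so that a trivalent graph of rank $l$ has $2l-2$ vertices.

Let $\Gamma_0$ be a graph of the same kind, except that it has one vertex of
valence four, with half-edges $p,q,r,s$. Replace this vertex by two vertices
joined by a new edge $x$, with the cyclic orders
\[
(p,q,x)(x,r,s),\qquad (p,r,x)(x,s,q),\qquad (p,s,x)(x,q,r). \tag{1.1}
\]
We call the three resulting trivalent graphs the {\it resolutions} of $\Gamma_0$.

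Let $R\subset{\mathbb Q}(t)$ be the ring of rational functions with no pole at
$t=1$. An {\it $l$-loop diagram} is a trivalent graph of rank $l$ whose edges
are oriented and labeled by elements of $R$. Let ${\cal A}_l$ be the rational
vector space spanned by the isomorphism classes of $l$-loop diagrams, subject
to the following relations.\\
(1) A diagram is linear in each label.\\
(2) One may reverse an edge and replace its label $f(t)$ by $f(t^{-1})$.\\
(3) At a given vertex, one may multiply the labels by $t$ for each outgoing
half-edge and by $t^{-1}$ for each incoming half-edge.\\
(4) Reversing the cyclic order at one vertex changes the sign.\\
(5) The three resolutions of a labeled graph $\Gamma_0$, with the new edge
labeled $1$, add up to zero.\\
Modulo (4), the relation (5) does not depend on the naming of the four half-edges.
For a diagram $D$, let $\overline D$ be the result of replacing $t$ by $t^{-1}$
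in every label.

The logarithm of the Kontsevich integral of an oriented knot $K\subset S^3$ is a
series of connected graphs with legs. It carries the same information as all
rational Vassiliev invariants of $K$. The {\it hair map} sends a diagram to
such a series, by expanding each label $f(e^h)$ in powers of $h$ and reading
$h^n$ as $n$ legs on the edge. Kricker \cite{Kr} proved Rozansky's conjecture
that, for $l\geq2$, the part of rank $l$ of the series of $K$ is the image of an
element of ${\cal A}_l$. Garoufalidis and Kricker \cite{GK} constructed such an element
\[ Z_l(K)\in{\cal A}_l \]
as an invariant of $K$. It is the {\it $l$-loop term of the rational Kontsevich
integral}. (They use a subring of $R$ for the labels. Two values that differ in
${\cal A}_l$ also differ in their space.)

Let $-K$ be $K$ with the opposite orientation. Trotter \cite{Tr} showed that
$K$ and $-K$ need not be isotopic. The quantum invariants attached to simple
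Lie algebras never separate them \cite{Ku1}, and whether the Kontsevich integral
does is a well-known problem \cite{Ku1}, \cite{Oh}. It amounts to asking for a
nonzero graph with an odd number of legs. Moskovich and Ohtsuki \cite{MO} showed
that there is none of rank $3$, and Kuperberg \cite{Ku2} recently did the same
for rank $4$. Positive answers are known for links with at least six components
\cite{Lin} and for $2$-string links \cite{DK}. To our knowledge, no term $Z_l$
has been shown to see the orientation of a knot. We prove that all terms with
$l\geq 3$ do.

A Seifert surface $F$ of a knot may be regarded as a {\it disk/band surface},
that is, as a disk with $2g$ bands attached. The cores of the bands form its
{\it spine}. A {\it $C_k$-move} \cite{Ha} is a surgery along a tree clasper with
$k-1$ nodes and $k+1$ leaves, each leaf being a small meridian of a strand.
A $C_k$-move on the spine carries the bands along and produces a new disk/band
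surface, which has the same Seifert matrix if $k\geq2$. Yasuhara
\cite{Ya} also made moves on the spine and read their effect on
the boundary. He did so to show that spatial $\theta$-curves do not commute up
to $C_k$-moves for $k\geq 12$.

Nonzero complex numbers $\alpha_1,...,\alpha_l$ are {\it independent} if
$\alpha_1^{n_1}\cdots\alpha_l^{n_l}\neq1$ for every nonzero
$(n_1,...,n_l)\in{\mathbb Z}^l$.

\medskip\noindent
{\bf Theorem 1.1.} {\em Let $l\geq3$, and let $F_0$ be a Seifert surface of a
knot whose Alexander polynomial has $l$ independent roots. Then there are
surfaces $F_1,F_2,...$, each obtained from the preceding one by a
$C_{2l-1}$-move on the spine, such that
\[ Z_l(\partial F_n)\neq Z_l(-\partial F_n) \]
for all $n\geq0$ with at most one exception.}

\medskip
The pretzel knot $P(2p-1,1-2p,2p-1)$ is invertible and bounds a disk/band
surface of genus one. Its Alexander polynomial is $((p-1)t-p)(pt-(p-1))$.
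The numbers $p/(p-1)$, with $p$ prime, are independent, as one sees by looking at
the largest prime in a relation. Apply Theorem 1.1 to the connected sum of these
knots over the first $l$ primes. This sum is invertible, so the exceptional index is $n=0$.

\medskip\noindent
{\bf Corollary 1.2.} {\em For every $l\geq3$ there is a knot $K$ of genus $l$
with $Z_l(K)\neq Z_l(-K)$. For $l=3$, such a knot is obtained from
\[ P(3,-3,3)\,\#\,P(5,-5,5)\,\#\,P(9,-9,9) \]
by one $C_5$-move on the spine of its Seifert surface. $\Box$}

\medskip\noindent
{\bf Corollary 1.3.} {\em Let $K$ be the knot of genus three constructed for
Corollary {\rm 1.2}. The knots $K\#K$ and $K\#(-K)$ have the same quantum
invariants for all simple Lie algebras and all finite dimensional
representations, but $Z_3$ separates them however they are oriented.}

\medskip
These results rest on the following linear functionals. Take the complete graph
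$K_4$ and a spanning tree, and name the remaining three edges
$e_{l-2},e_{l-1},e_l$. Choose $l-3$ disjoint arcs in the interior of one edge of
the tree, and join the two ends of the $i$-th arc by a new edge $e_i$. We obtain a
trivalent graph $G_l$ of rank $l$, in which the complement of $e_1,...,e_l$ is a
spanning tree. Fix any cyclic orders and edge orientations on $G_l$.

\medskip\noindent
{\bf Theorem 1.4.} {\em Let $l\geq3$, and let $\alpha_1,...,\alpha_l$ be
independent. There is a complex valued function $W$ on the $l$-loop diagrams with
labels in ${\mathbb C}(t)$ which is ${\mathbb C}$-linear in each label, respects
the relations {\rm (1)--(5)}, and has the following properties.

{\rm (a)} $W(\overline D)=-W(D)$.

{\rm (b)} $W(D)=0$ unless at least $l$ labels of $D$ have a pole in the
multiplicative group generated by $\alpha_1,...,\alpha_l$.

{\rm (c)} $W(D)\neq0$ if $D$ is $G_l$ with the label $1/(t-\alpha_i)$ on $e_i$
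$(i=1,...,l)$ and the label $1$ on all other edges.}

\medskip
Divide the numbers $p/(p-1)$ into infinitely many disjoint $l$-tuples, and let
$D_j$ and $W_j$ be the diagram in (c) and the functional for the $j$-th tuple.
Then $W_j(D_k-\overline D_k)$ is nonzero exactly when $j=k$. So the elements
$D_k-\overline D_k$ of ${\cal A}_l$ are linearly independent. Their images under
the hair map involve only graphs with an odd number of legs. Hence the
vanishing theorems of \cite{MO} and \cite{Ku2} give

\medskip\noindent
{\bf Corollary 1.5.} {\em The hair map has infinite dimensional kernel on
${\cal A}_3$ and on ${\cal A}_4$. $\Box$}

\medskip\noindent
{\bf Remarks.}
(1) The bound $l\geq3$ is sharp. Reversing $K$ inverts the generator $t$ of the
homology of its complement, so $Z_l(-K)=\overline{Z_l(K)}$. Every $2$-loop
diagram satisfies $\overline D=D$. For the $\theta$-graph, exchange the two
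vertices. For the dumbbell, flip the two circles, and note that by (3) only the
value at $t=1$ of the middle label matters.\\
(2) Patureau-Mirand \cite{PM} was the first to show that the hair map is not
injective. His element has polynomial labels, is built from Vogel's zero
divisor, and has a much larger number of loops.\\
(3) The only property of $Z_l$ used for Theorem 1.1 and Corollaries 1.2 and 1.3
is the surgery formula, Theorem 3.1 below. Lescop's equivariant configuration
space integral satisfies the same formula \cite{Le}, so these three results hold for it too.\\
(4) We do not obtain a Vassiliev invariant that detects orientation. Indeed, for
$l=3,4$ the difference $Z_l(K)-Z_l(-K)$ is killed by the hair map. What
Corollary 1.2 shows is that either Vassiliev invariants detect orientation, or
the rational form separates strictly more knots than the Kontsevich integral.

\medskip
Our method needs at least three independent roots, and it leaves the following question.

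\medskip\noindent
{\bf Problem.} Is there a knot of genus one, or a knot with trivial Alexander
polynomial, that is separated from its reverse by some $Z_l$?

\bigskip\noindent
{\bf 2. Marked graphs and residues of diagrams}

\medskip
Fix independent numbers $\alpha_1,...,\alpha_l$. For
$m=(m_1,...,m_l)\in{\mathbb Z}^l$ write $t^m=t_1^{m_1}\cdots t_l^{m_l}$ and
$\alpha^m=\alpha_1^{m_1}\cdots\alpha_l^{m_l}$. The {\it level} of $m\neq0$ is
the largest $k$ with $m_k\neq0$. For $Q\in{\mathbb C}(t_1,...,t_l)$, set
\[
\rho(Q)=\mathop{\rm Res}_{t_l=\alpha_l}\cdots\mathop{\rm Res}_{t_1=\alpha_1}
\frac{Q}{t_1\cdots t_l},
\]
where the residue in $t_k$ is taken over the field ${\mathbb C}(t_{k+1},...,t_l)$.
Iterated residues of this kind are a standard tool for arrangements of
hyperplanes and subtori; see for example \cite{Sz}.

\medskip\noindent
{\bf Lemma 2.1.} {\em Let $Q=P/\prod_j(t^{m(j)}-\beta_j)$, where $P$ is a Laurent
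polynomial, $m(j)\in{\mathbb Z}^l-\{0\}$ and $\beta_j\in{\mathbb C}^*$. If
$\rho(Q)\neq0$, then for each $k=1,...,l$ there is a $j$ such that $m(j)$ has
level $k$ and $\alpha^{m(j)}=\beta_j$.}

\medskip\noindent
{\bf Proof.} A factor of level at least $2$ stays nonzero in
${\mathbb C}(t_2,...,t_l)$ when we put $t_1=\alpha_1$. So the first residue is zero
unless a factor of level $1$ vanishes at $\alpha_1$. This proves the case $k=1$.
The first residue is a Laurent polynomial in $t_2,...,t_l$ divided by powers
of the factors of level at least $2$, with $\alpha_1$ substituted for $t_1$.
This is a function of the same form in $l-1$ variables, and induction
applies. $\Box$

\medskip
An oriented edge $e$ of a graph $\Gamma$ defines a class
$[e]\in H^1(\Gamma;{\mathbb Z})$, which counts how often a cycle runs through $e$.
This class is zero if $e$ is a {\it bridge}, i.e., a separating edge, and it is
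primitive otherwise. For a half-edge $q$, let $[q]$ be the class of its edge,
oriented away from the vertex at $q$. The classes of the half-edges at any vertex
add up to zero.

A {\it marking} of a graph $\Gamma$ of rank $l$ is an ordered basis
$b=(b_1,...,b_l)$ of $H^1(\Gamma;{\mathbb Z})$. It identifies this group with
${\mathbb Z}^l$, so every edge other than a bridge has a level. We call the
marking {\it adapted} if there are edges of all the levels $1,...,l$. Collapsing the
new edge identifies the cohomology of a resolution of $\Gamma_0$ with that of
$\Gamma_0$, and it preserves the classes of the old edges.

An {\it odd weight} of rank $l$ is a real valued function $u(\Gamma,b)$ on the
isomorphism classes of marked trivalent graphs of rank $l$ such that\\
(W1) $u$ changes sign when the cyclic order at one vertex is reversed,\\
(W2) $u(\Gamma,b)=0$ if $\Gamma$ has a bridge,\\
(W3) $u(\Gamma,-b)=-u(\Gamma,b)$, and\\
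(W4) $u(\Gamma_1,b)+u(\Gamma_2,b)+u(\Gamma_3,b)=0$ if
$\Gamma_1,\Gamma_2,\Gamma_3$ are the resolutions of $\Gamma_0$ and $b$ is an
adapted marking of $\Gamma_0$.

The {\it standard marking} of $G_l$ is $([e_1],...,[e_l])$.
The next lemma is a form of the familiar fact that the tetrahedron is nonzero for
both sign conventions in Kontsevich's graph complex.

\medskip\noindent
{\bf Lemma 2.2.} {\em There is an odd weight $u_3$ of rank $3$ which is nonzero on
$G_3=K_4$ with any marking.}

\medskip\noindent
{\bf Proof.} Take as a model of $K_4$ the edges of a regular tetrahedron, with the
cyclic orders that are counterclockwise from outside. A transposition of two
vertices is induced by a reflection, so it reverses all four cyclic orders. It
exchanges two faces and reverses the boundary orientation of every face. Hence
its determinant on $H_1(K_4)\cong{\mathbb Z}^3$ is $(-1)\cdot(-1)^3=1$. It follows
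that every automorphism of $K_4$ reverses an even number of cyclic orders and has
determinant $1$ on cohomology.

Fix an orientation of $H^1(K_4;{\mathbb R})$. If the underlying graph of $\Gamma$
is not $K_4$, put $u_3(\Gamma,b)=0$. Otherwise choose an isomorphism $g$ from it
to the model. Let $n$ be the number of vertices at which $g$ reverses the cyclic
order, and let $\delta=\pm1$ be the sign of the basis to which $g$ carries $b$.
Put $u_3(\Gamma,b)=(-1)^n\delta$. By the first paragraph this is independent of
$g$. The properties (W1) and (W2) are clear, and (W3) holds because the rank is odd.

We check (W4) for every marking. We may assume that some resolution is $K_4$.
Then $\Gamma_0$ is $K_4$ with one edge collapsed, so its $4$-valent vertex is
joined by two edges to each of the other two vertices $v,w$. Name the half-edges
so that $p,q$ lead to $v$ and $r,s$ lead to $w$. The first resolution in (1.1) has
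double edges and weight $0$. Exchanging the edges $r$ and $s$ gives an isomorphism
from the second resolution to the third. It reverses exactly two cyclic orders,
namely the one at $w$ and the one at the new vertex containing $q$. On
$H_1(\Gamma_0)$ this exchange negates the cycle formed by $r$ and $s$, and it is the
identity modulo that cycle. So its determinant is $-1$, and
$u_3(\Gamma_3,b)=-u_3(\Gamma_2,b)$. $\Box$

\medskip\noindent
{\bf Lemma 2.3.} {\em For every $l\geq3$ there is an odd weight $u_l$ of rank $l$
which is nonzero on $G_l$ with the standard marking.}

\medskip\noindent
{\bf Proof.} Let $l\geq4$, and suppose that $u_{l-1}$ has been constructed. Fix real
numbers $\eta_2,...,\eta_l$ that are linearly independent over ${\mathbb Q}$. For a
marked graph $(\Gamma,b)$, let $\eta:H^1(\Gamma;{\mathbb Z})\rightarrow{\mathbb R}$
be the homomorphism with $\eta(b_1)=0$ and $\eta(b_i)=\eta_i$ for $i\geq2$.

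Let $e$ be an unoriented edge of a trivalent graph $\Gamma$ with $[e]=\pm b_1$.
We define a number $u(\Gamma,b;e)$. If both ends of $e$ are at one vertex, it is $0$.
Otherwise, delete $e$ and erase the two resulting vertices of valence two. This
gives a trivalent graph $\Gamma^e$ of rank $l-1$. Since
$H^1(\Gamma^e;{\mathbb Z})=H^1(\Gamma;{\mathbb Z})/{\mathbb Z}b_1$, the images of
$b_2,...,b_l$ form a marking $b'$ of $\Gamma^e$. Let $y$ and $z$ be the half-edges
that follow $e$ in the cyclic orders at its two ends. Set
\[
u(\Gamma,b;e)=\eta([y])\,\eta([z])\,u_{l-1}(\Gamma^e,b'),\qquad
u_l(\Gamma,b)=\sum_{e:\ [e]=\pm b_1}u(\Gamma,b;e).
\]

At an end of $e$, the other two half-edges have opposite values of $\eta$. This and
(W1) for $u_{l-1}$ give (W1). Replacing $b$ by $-b$ changes the sign of each of the
three factors, which gives (W3). Next we note that
\[
u(\Gamma,b;e)=0\quad\mbox{if some edge $e'\neq e$ has $[e']\in{\mathbb Z}b_1$}. \tag{2.1}
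\]
Indeed, such an edge becomes part of a bridge of $\Gamma^e$. In particular (W2) holds.

We prove (W4). Since $b$ is adapted, $\Gamma_0$ has an edge of class $\pm b_1$.
By (2.1), the new edge of a resolution contributes nothing to $u_l$. So it is
enough to show that
\[
u(\Gamma_1,b;e)+u(\Gamma_2,b;e)+u(\Gamma_3,b;e)=0 \tag{2.2}
\]
for each edge $e$ of $\Gamma_0$ of class $\pm b_1$. Let $v$ be the $4$-valent
vertex. There are three cases.

{\it Neither end of $e$ is at $v$.} We may assume that the ends of $e$ are distinct.
The graphs $\Gamma_j^e$ are the resolutions of the graph $\Gamma_0^e$ obtained
from $\Gamma_0$ by the same deletion. The marking $b'$ of $\Gamma_0^e$ is adapted,
because an edge of level $k\geq2$ of $\Gamma_0$ lies in an edge of level $k-1$ of
$\Gamma_0^e$. The factor $\eta([y])\eta([z])$ is common to the three terms. So (2.2)
follows from (W4) for $u_{l-1}$.

{\it One end of $e$ is at $v$.} Name this half-edge $p$. By (1.1), the three marked
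graphs $\Gamma_j^e$ coincide, with the cyclic order $(q,r,s)$ at $v$. The factor
from the other end of $e$ is also common. The remaining factors are
$\eta([q]),\eta([r]),\eta([s])$, and their sum is $-\eta([p])=0$.

{\it Both ends of $e$ are at $v$.} Name these half-edges $p$ and $q$. The first term
of (2.2) is $0$ by definition, and the marked graphs $\Gamma_2^e$ and $\Gamma_3^e$
coincide. In $\Gamma_3$, the half-edges following $p$ and $q$ are $s$ and $r$, so the
factor is $\eta([s])\eta([r])$. In $\Gamma_2$ they are $r$ and the half-edge $x$ at the
vertex $(x,s,q)$. There $\eta([x])=-\eta([s])$, so the factor is
$-\eta([r])\eta([s])$. This proves (2.2).

Finally, let $b$ be the standard marking of $G_l$. Deleting $e_1$ gives $G_{l-1}$ with
its standard marking, and this graph has no bridge. So $e_1$ is the only edge of $G_l$
with class in ${\mathbb Z}b_1=\ker\eta$. Hence $u_l(G_l,b)=u(G_l,b;e_1)$, and all three
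factors of this number are nonzero. (Here the edge orientations of $G_{l-1}$ are those
induced from $G_l$; the induction applies to any choice of them.) $\Box$

\medskip\noindent
{\bf Proof of Theorem 1.4.} Let $D$ be a diagram with underlying graph $\Gamma$ and
labels $f_e\in{\mathbb C}(t)$. If $\Gamma$ has a bridge, put $W(D)=0$. Otherwise, for a
marking $b$ let $m(e)\in{\mathbb Z}^l-\{0\}$ be the coordinate vector of $[e]$, and put
\[
Q_{D,b}=\prod_e f_e(t^{m(e)}),\qquad
W(D)=\sum_b u_l(\Gamma,b)\,\rho(Q_{D,b}),
\]
where $b$ runs over all markings of $\Gamma$.

We first show that the sum is finite. Let
$\chi_b:H^1(\Gamma;{\mathbb Z})\rightarrow{\mathbb C}^*$ be the homomorphism with
$\chi_b(b_i)=\alpha_i$. It is injective because the $\alpha_i$ are independent, and
therefore it determines $b$. Suppose that $\rho(Q_{D,b})\neq0$. By Lemma 2.1,
\[
\begin{array}{l}
\mbox{for each $k=1,...,l$ there is an edge $e$ of level $k$}\\
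\mbox{such that $\chi_b([e])$ is a pole of $f_e$.}
\end{array} \tag{2.3}
\]
The classes of these $l$ edges generate a subgroup of finite index. There are finitely
many choices of edges and poles, and each choice allows only finitely many
homomorphisms to ${\mathbb C}^*$. So only finitely many $b$ contribute.

The function $Q_{D,b}$ is linear in each label. It is unchanged by the operation in (2),
and also by the one in (3), because the classes of the half-edges at a vertex add up
to zero. The relation (4) follows from (W1).

Consider (5). If $\Gamma_0$ has a bridge, then so do its resolutions, and all three
terms vanish. Otherwise let $Q_b$ be the product $\prod_ef_e(t^{m(e)})$ over the edges of
$\Gamma_0$. Since the new edge is labeled $1$, and by (W2), the sum of the three values of $W$ is
\[
\sum_b\bigl(u_l(\Gamma_1,b)+u_l(\Gamma_2,b)+u_l(\Gamma_3,b)\bigr)\,\rho(Q_b).
\]
If $\rho(Q_b)\neq0$, then $b$ is an adapted marking of $\Gamma_0$ by Lemma 2.1. So every
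summand vanishes by (W4).

We have $Q_{\overline D,b}=Q_{D,-b}$, so (a) follows from (W3). The property (b) follows
from (2.3). For the diagram in (c), (2.3) forces $\chi_b([e_i])=\alpha_i$ for all $i$, so
only the standard marking $b$ contributes. For it $Q_{D,b}=\prod_i(t_i-\alpha_i)^{-1}$, and
\[
W(D)=\frac{u_l(G_l,b)}{\alpha_1\cdots\alpha_l}\neq0 .\quad\Box
\]

\bigskip\noindent
{\bf 3. Disk/band surfaces and the surgery formula}

\medskip
Let $K$ be an oriented knot and $\widetilde X$ the infinite cyclic cover of its exterior.
Two disjoint oriented closed curves in $\widetilde X$, with disjoint projections, have an
{\it equivariant linking number} in $R$. Modulo Laurent polynomials it depends only on
their homology classes, and it gives the {\it Blanchfield pairing}. We use its
${\mathbb C}$-bilinear extension
\[
{\rm Bl}:A\times A\rightarrow{\mathbb C}(t)/{\mathbb C}[t^{\pm1}],\qquad
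A=H_1(\widetilde X;{\mathbb C}).
\]
The following facts are classical; see for example \cite{FP}. The space $A$ is finite
dimensional, and the eigenvalues of $t$ on it are the nonzero roots of the Alexander
polynomial. The pairing is nondegenerate, and
${\rm Bl}(ty,z)=t\,{\rm Bl}(y,z)={\rm Bl}(y,t^{-1}z)$. Let $F$ be a disk/band surface for
$K$ with Seifert matrix $V$, and lift $S^3-F$ to $\widetilde X$. The meridians of the bands
then give elements of $A$, which we call the {\it band classes}. With these as generators,
$A$ is the cokernel of $tV-V^T$ over ${\mathbb C}[t^{\pm1}]$. The values of ${\rm Bl}$ on the
band classes depend only on $V$.

\medskip\noindent
{\bf Lemma 3.0.} {\em The band classes span $A$ over ${\mathbb C}$.}

\medskip\noindent
{\bf Proof.} Let $M$ be their span. For $y\in{\mathbb C}^{2g}$ we have
$(V-V^T)y=(1-t)Vy$ in $A$. The matrix $V-V^T$ is invertible, and so is the operator $1-t$
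on $A$. Hence $(1-t)^{-1}$ preserves $M$. Since $M$ is finite dimensional, $t$ and $t^{-1}$
preserve $M$ too. Thus $M=A$. $\Box$

\medskip
A {\it Y-graph} is a tree clasper with one node and three leaves, where now the leaves may
be arbitrary framed knots. Let $Y=Y_1\cup\cdots\cup Y_{2l-2}$ be a disjoint union of
Y-graphs in the exterior of $K$, all of whose leaves have linking number $0$ with $K$.
An orientation of the surface of $Y_i$ orients its leaves and orders them cyclically. Lift
each $Y_i$ to $\widetilde X$. A partition of the set of all leaves into pairs gives a graph,
with one vertex for each $Y_i$ and one edge for each pair. Label each edge by the equivariant
linking number of the two lifted leaves. Let $\langle Y\rangle\in{\cal A}_l$ be the sum of the
connected diagrams that arise in this way. For $I\subset\{1,...,2l-2\}$, let $K_I$ be the knot
in a homology sphere obtained by surgery along $\bigcup_{i\in I}Y_i$. The invariant $Z_l$ is
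defined for such knots as well.

\medskip\noindent
{\bf Theorem 3.1.} (Garoufalidis and Rozansky \cite{GR}; see also \cite{Mo})
\[
\sum_{I\subset\{1,...,2l-2\}}(-1)^{|I|}Z_l(K_I)=\langle Y\rangle .\quad\Box
\]

Other conventions change the right side by a fixed sign, or replace $t$ by $t^{-1}$ in it.
By Theorem 1.4(a), this has no effect on what follows.

Suppose now that $\alpha_1,...,\alpha_l$ are independent roots of the Alexander polynomial of
$K$, and let $W$ be given by Theorem 1.4. Cut $G_l$ at the midpoints of $e_1,...,e_l$. The
result is a tree $T_l$ with $2l-2$ trivalent vertices and $2l$ ends. Number the ends so that
$e_i$ is recovered by joining the end $2i-1$ to the end $2i$, in this direction.

Let $a_1,...,a_{2l}\in A$, and let $\pi$ be a partition of $\{1,...,2l\}$ into pairs. For each
pair $i<j$ of $\pi$, join the end $i$ of $T_l$ to the end $j$, and label the resulting edge by a
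rational function representing ${\rm Bl}(a_i,a_j)$. Label the other edges by $1$, and call this
diagram $D_\pi$. Only $l$ of its labels can have poles. So, by Theorem 1.4(b), adding a Laurent
polynomial to one of them does not change $W(D_\pi)$. Thus
\[
\Phi(a_1,...,a_{2l})=\sum_\pi W(D_\pi)
\]
is a well-defined multilinear form on $A$.

\medskip\noindent
{\bf Lemma 3.2.} {\em There are band classes $a_1,...,a_{2l}$, not necessarily distinct, with
$\Phi(a_1,...,a_{2l})\neq0$.}

\medskip\noindent
{\bf Proof.} By Lemma 3.0, it is enough to show that $\Phi\neq0$. Let $A_\lambda$ be the
generalized eigenspace of $t$ for the eigenvalue $\lambda$. If $y\in A_\lambda$ and $z\in A_\mu$,
then ${\rm Bl}(y,z)$ is killed by a power of $t-\lambda$ and by a power of $t^{-1}-\mu$. So it is
zero unless $\lambda\mu=1$.

Choose an eigenvector $y_i\in A_{\alpha_i}$. By nondegeneracy there is
$z_i\in A_{1/\alpha_i}$ with ${\rm Bl}(y_i,z_i)\neq0$. This value is killed by $t-\alpha_i$, so
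after scaling $z_i$ it is $1/(t-\alpha_i)$. The $2l$ numbers $\alpha_i^{\pm1}$ are distinct. Hence
only the partition $\{1,2\},\{3,4\},...,\{2l-1,2l\}$ contributes to
$\Phi(y_1,z_1,...,y_l,z_l)$. Its contribution is nonzero by Theorem 1.4(c). $\Box$

\medskip
Let $T$ be a tree clasper in $S^3-F$ with the shape of $T_l$, whose leaves are small disjoint
meridians of bands. Let $a_i$ be the band class at the $i$-th leaf. Surgery along $T$ is a
$C_{2l-1}$-move on the spine. It does not change $S^3$, and it turns $F$ into a disk/band surface
$F'$ with the same Seifert matrix. In the terms of \cite[Section 3]{Ya}, the boundary changes by
a parallel of this move with weight $(2,...,2)$. We write $w(K)=W(Z_l(K))$.

\medskip\noindent
{\bf Proposition 3.3.} {\em There is a sign $\varepsilon$, determined by $T$ and the orientations
of the meridians, such that
\[
\begin{array}{rcr}
w(\partial F')-w(\partial F)&=&\varepsilon\,\Phi(a_1,...,a_{2l}),\\[1mm]
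w(-\partial F')-w(-\partial F)&=&-\varepsilon\,\Phi(a_1,...,a_{2l}).
\end{array}
\]
For given bands, $T$ can be chosen so that $\varepsilon=1$.}

\medskip\noindent
{\bf Proof.} Cut each edge of $T$ that joins two nodes, and insert there a small Hopf link of two
new leaves. This does not change the result of the surgery \cite{Ha}. We get a union $Y$ of $2l-2$
Y-graphs. It lies in $S^3-F$, so Theorem 3.1 applies to $K=\partial F$, and we may lift all of $Y$
to the chosen copy of $S^3-F$.

Let $I$ be a nonempty proper subset of $\{1,...,2l-2\}$. Since $T$ is connected, some $Y_i$ with
$i\in I$ has a new leaf whose partner is absent. This leaf is $0$-framed and bounds a disk whose
interior misses $K$ and all $Y_j$ with $j\in I$. So $Y_i$ may be discarded \cite{Ha}. Repeating
this, we see that $K_I=K$. The left side of the formula in Theorem 3.1 is therefore
$Z_l(\partial F')-Z_l(\partial F)$.

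A new leaf has equivariant linking number $\pm1$ with its partner and $0$ with every other leaf.
So the only partitions that contribute to $\langle Y\rangle$ are those that rebuild the tree $T_l$
and pair its $2l$ original leaves among themselves. These give the diagrams $D_\pi$ up to a common
sign $\varepsilon$. This sign comes from the Hopf links, the cyclic orders and the orientations of
the original leaves. Applying $W$, we obtain the first equality. A half twist in the edge of $T$
next to a leaf reverses the orientation of that leaf, and hence changes $\varepsilon$.

Now reverse the orientation of the knot and keep $Y$. The only change in the formula is that the
generator $t$ of the covering group is replaced by $t^{-1}$. Therefore
$Z_l(-\partial F')-Z_l(-\partial F)=\overline{\langle Y\rangle}$, and the second equality follows
from Theorem 1.4(a). $\Box$

\medskip\noindent
{\bf Proof of Theorem 1.1.} Choose bands of $F_0$ by Lemma 3.2, and let $c\neq0$ be the value of
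$\Phi$ on their classes. This value depends only on the Seifert matrix and the choice of bands. So we
can apply Proposition 3.3 repeatedly, always with these bands and with $\varepsilon=1$. We obtain
surfaces $F_1,F_2,...$ such that
\[
w(\partial F_n)-w(-\partial F_n)=w(\partial F_0)-w(-\partial F_0)+2nc .
\]
The right side vanishes for at most one $n$. $\Box$

\medskip\noindent
{\bf Proof of Corollary 1.3.} The quantum invariant attached to an irreducible representation of a
simple Lie algebra takes the same value on $K$ and $-K$ \cite{Ku1}. After division by its value on
the unknot, it is multiplicative under connected sum. So it agrees on $K\#K$ and $K\#(-K)$. The
case of a general representation follows by additivity.

Let $l=3$, and let $J=\partial F_0$ be the sum of three pretzel knots in Corollary 1.2. Thus $J=-J$
and $K=\partial F_1$. Let $T$ and $c$ be the clasper and the number used to pass from $F_0$ to $F_1$.
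The Blanchfield pairing of a connected sum is the orthogonal sum of those of the summands. So
Proposition 3.3, applied to $T$ and a boundary connected sum of $F_0$ with another Seifert surface, gives
\[
w(K\#L)=w(J\#L)+c,\qquad w((-K)\#L)=w(J\#L)-c
\]
for every oriented knot $L$. With $w_0=w(J\#J)$, it follows that
\[
w(K\#K)=w_0+2c,\qquad w(-(K\#K))=w_0-2c,\qquad w(K\#(-K))=w_0 .
\]
The knot $K\#(-K)$ is isotopic to its reverse, and $c\neq0$. This completes the proof. $\Box$

\bigskip
{\footnotesize
\begin{thebibliography}{99}

\bibitem{DK} S. V. Duzhin and M. V. Karev: Detecting the orientation of long links by finite
type invariants, arXiv:math/0507015.

\bibitem{FP} S. Friedl and M. Powell: A calculation of Blanchfield pairings of 3-manifolds and
knots, {\it Mosc. Math. J.}, 17, 59-77, 2017.

\bibitem{GK} S. Garoufalidis and A. Kricker: A rational noncommutative invariant of boundary
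links, {\it Geom. Topol.}, 8, 115-204, 2004.

\bibitem{GR} S. Garoufalidis and L. Rozansky: The loop expansion of the Kontsevich integral, the
null-move and $S$-equivalence, {\it Topology}, 43, 1183-1210, 2004.

\bibitem{Ha} K. Habiro: Claspers and finite type invariants of links, {\it Geom. Topol.}, 4,
1-83, 2000.

\bibitem{Kr} A. Kricker: The lines of the Kontsevich integral and Rozansky's rationality
conjecture, arXiv:math/0005284.

\bibitem{Ku1} G. Kuperberg: Detecting knot invertibility, {\it J. Knot Theory Ramifications}, 5,
173-181, 1996.

\bibitem{Ku2} G. Kuperberg: Odd Vassiliev invariants vanish at four loops, arXiv:2608.11334.

\bibitem{Le} C. Lescop: A universal equivariant finite type knot invariant defined from
configuration space integrals, arXiv:1306.1705.

\bibitem{Lin} X.-S. Lin: Finite type link-homotopy invariants, {\it Enseign. Math.}, 47, 315-327,
2001.

\bibitem{MO} D. Moskovich and T. Ohtsuki: Vanishing of 3-loop Jacobi diagrams of odd degree,
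{\it J. Combin. Theory Ser. A}, 114, 919-930, 2007.

\bibitem{Mo} D. Moussard: Splitting formulas for the rational lift of the Kontsevich integral,
{\it Algebr. Geom. Topol.}, 20, 303-342, 2020.

\bibitem{Oh} T. Ohtsuki (ed.): Problems on invariants of knots and 3-manifolds, {\it Geom. Topol.
Monogr.}, 4, 377-572, 2002.

\bibitem{PM} B. Patureau-Mirand: Noninjectivity of the ``hair'' map, {\it Algebr. Geom. Topol.},
12, 415-420, 2012.

\bibitem{Sz} A. Szenes: Iterated residues and multiple Bernoulli polynomials, {\it Internat. Math.
Res. Notices}, no. 18, 937-956, 1998.

\bibitem{Tr} H. F. Trotter: Non-invertible knots exist, {\it Topology}, 2, 275-280, 1963.

\bibitem{Ya} A. Yasuhara: $C_k$-moves on spatial theta-curves and Vassiliev invariants,
arXiv:math/0104177.

\end{thebibliography}}
\end{document}
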